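\documentclass[reqno]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\heading}[1]{\par\medskip\refstepcounter{theorem}%
\noindent\textbf{\thetheorem. #1}\ }
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sys}{\mathcal S}
\newcommand{\sS}{\mathsf S}
\newcommand{\sP}{\mathsf P}
\newcommand{\sI}{\mathsf I}
\newcommand{\sR}{\mathsf R}
\newcommand{\sW}{\mathsf W}
\newcommand{\sD}{\mathsf D}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[One-Relator Groups and Rewriting]
{One-Relator Groups and Rewriting with Finitely Many Rules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every one-relator group with at least three generators has a
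finite complete rewriting system. In particular, $G*\Z$ has such a system for
every one-relator group $G$. The proof is an induction in the manner of Magnus,
in which we construct finite rewriting systems for the cosets of Magnus
subgroups. The inductive step depends on a device, which we call probing, for
moving letters against the direction of the usual rules. A second construction
absorbs into an HNN splitting the free factors which the induction creates.
\end{abstract}

\maketitle

\section{Introduction}

In 1932 Magnus \cite{Magnus} solved the word problem for groups with a single
defining relation. His algorithm is a recursion through a succession of other
one-relator groups, and it bears little resemblance to the way in which words
are usually handled by a computer. There one hopes for a finite list of rules,
each replacing one string by another, which can be applied in any order and
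always lead to the same normal form. Such a list is called a \textit{finite
complete rewriting system}. It is what the Knuth--Bendix process \cite{KB}
delivers when it stops. Does every one-relator group have one?

This is a long-standing question. A solvable word problem is not enough, since
Squier \cite{Squier} found a homological obstruction. But one-relator groups
have all the homological finiteness one could ask for, by a theorem of Lyndon
\cite{Lyndon}.

When the Knuth--Bendix process fails to stop, one response is to accept
infinitely many rules. Epstein and Sanders \cite{ES} hold such a set of rules in
a two-variable automaton, and prove that their procedure stabilizes if the group
is \textit{shortlex}-automatic. However, one-relator groups can be very far from
automatic. Automatic groups satisfy a quadratic isoperimetric inequality,
whereas the Dehn function of the Baumslag--Gersten group outgrows every fixed
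tower of exponentials \cite{Gersten}.

In this paper we keep the number of rules finite, and give up control of the
alphabet and of the ordering. Our main result, Theorem~\ref{main}, is that
\textit{every group with one defining relator and a finite number $d\ge3$ of
generators has a finite complete rewriting system}. There is no hypothesis on
the relator. It follows that $G*\Z$ has such a system for every one-relator
group $G$. We do not settle the question for two-generator groups themselves;
the difficulty is explained in Section~\ref{future}.

Finite complete systems were known for various special one-relator groups, for
example surface groups \cite{LeC}. The closest previous work is that of Gray and
Linton \cite{GL}. They prove that, if $G$ is the fundamental group of a finite
graph of finitely generated free groups, then the free product of $G$ with some
finitely generated free group has a finite complete system, and they give
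applications to one-relator groups. We owe to them the idea of working up to a
free factor, and our Proposition~\ref{gog} is a combination theorem of the same
kind as theirs. Rules which push elements of an edge group through a stable
letter are older; see \cite{GS,HS}. The use of an extra symbol to rewrite cosets
is familiar from coset automatic structures \cite{HH}.

A general one-relator group is built from a long sequence of HNN extensions
along Magnus subgroups. A combination theorem will carry us up one step,
provided that we can rewrite the cosets of these subgroups. To go up another
step, we need to rewrite the cosets of the Magnus subgroups of the group just
constructed. This is the heart of the matter, and it occupies
Sections~\ref{motivation} to~\ref{correctness}. The other new point is
Proposition~\ref{merge}, which allows us to dispose of the free factor at the
end.

\section{String rewriting}

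In this section we fix terminology. The standard material can be found in
\cite{BO}.

A \textit{rule} over a finite alphabet is a pair of strings, written $u\to v$.
To \textit{rewrite} a string is to replace an occurrence of $u$ in it by $v$. A
string which cannot be rewritten is \textit{irreducible}. A set of rules is
\textit{Noetherian} if there is no infinite sequence of rewrites. It is
\textit{complete} if it is Noetherian and each class of the congruence which it
generates contains just one irreducible string. By Newman's lemma, a Noetherian
set of rules is complete if any two strings obtained from a third by single
rewrites have a common descendant. We say that a group \textit{has a finite
complete rewriting system} if it is presented as a monoid by a finite complete
set of rules over some finite alphabet.

Until the last step, we will allow ourselves to say which letters may follow
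which.

\begin{defn}\label{system}
A \textit{system} for a group $G$ consists of a finite non-empty directed graph
and a finite set of rules, as follows. The vertices of the graph are called
\textit{objects} and its edges are called \textit{letters}. Each letter has a
\textit{value} in $G$, and the value $\overline w$ of a path $w$ is the product
of the values of its letters. In each rule $u\to v$, the two sides are paths
with the same source, target and value, and $u$ is not empty. We require that:
\begin{enumerate}
\item the rules are Noetherian;
\item for any objects $o$, $o'$ and any $g\in G$, there is exactly one
irreducible path from $o$ to $o'$ with value $g$.
\end{enumerate}
Irreducible paths are also called \textit{normal}.
\end{defn}

A system with only one object is the same thing as a finite complete rewriting
system for $G$. For example, a free group with a given finite basis has the
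\textit{free system}, with one object and with the rules of free cancellation.
We write $F_m$ for the free group of rank $m$.

\section{Markers}

\begin{defn}\label{markers}
Let $\Sys$ be a system for $G$ and let $H\le G$. Suppose we are given finitely
many further symbols, called \textit{markers}, each with a source object and a
value in $G$. A \textit{marked path} $w\mu$ is a path $w$, possibly empty,
followed by a marker $\mu$ whose source is the target of $w$. It
\textit{represents} the coset $\overline{w\mu}H$. Suppose we are also given
finitely many \textit{marker rules} $u\mu\to u'\mu'$, in which the two sides
have the same source and represent the same coset. We require that:
\begin{enumerate}
\item the rules of $\Sys$ and the marker rules, taken together, are Noetherian
on marked paths;
\item for any object $o$ and any coset $gH$, there is exactly one irreducible
marked path with source $o$ which represents $gH$.
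\end{enumerate}
If this can be arranged, we say that $\Sys$ \textit{admits markers} for $H$. We
say that $H$ is \textit{rewritable} in $G$ if some system for $G$ admits markers
for $H$.
\end{defn}

When several subgroups are involved, their sets of markers are taken to be
disjoint.

\begin{example}\label{easy}
Every system for $G$ admits markers for the trivial subgroup: use a single
marker and no marker rules. It also admits markers for $G$ itself. Take one
marker $\mu_o$, with value $1$, at each object $o$, and a rule
$x\mu_{o'}\to\mu_o$ for each letter $x$ from $o$ to $o'$. The Noetherian
condition holds because the deletion of a last letter can always be postponed.
\end{example}

\begin{example}\label{free}
The free system for a free group $F$ admits markers for every finitely generated
subgroup $H$. Consider the Schreier graph on $F/H$, in which an edge labelled
$x$ leads from $p$ to $xp$. It consists of a finite connected subgraph $C$, with
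trees attached \cite{Stallings}. Take a marker $\mu_p$ representing $p$ for each
vertex $p$ of $C$, and a rule $x\mu_p\to\mu_{xp}$ for each directed edge of $C$.
Read from right to left, an irreducible marked path describes a reduced path
which starts at a vertex of $C$ and uses no edge of $C$. Each coset is the end
of exactly one such path.

If $H$ is generated by part of the basis, there is a single marker, with value
$1$, and its rules delete a final letter belonging to $H$.
\end{example}

\heading{Separators.}
We will build new systems by joining old ones together with extra letters,
called \textit{separators}. These cut a path into \textit{segments}, possibly
empty, each of which is a path in one of the old systems. Each separator is
either \textit{pushing} or \textit{pulling}. A marker at the end of the whole
path is treated as a pushing separator with nothing to its right.

\begin{lemma}\label{termination}
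Consider a sequence of rewrites during which no separator is created or
destroyed, and none changes from pushing to pulling or conversely. Suppose that
each step has one of the following forms.
\begin{enumerate}
\item A rule is applied inside a segment.
\item A pushing separator is regarded as a marker for the segment on its left, a
marker rule is applied, and some letters are added at the beginning of the
segment on its right.
\item At a pulling separator, the first letter of the segment on the right is
removed, and some letters are added at the end of the segment on the left.
\end{enumerate}
Suppose that the rules for each segment are Noetherian, and remain so when the
marker rules of a pushing separator on its right are included. Then the sequence
is finite.
\end{lemma}

\begin{proof}
Draw an arrow at each separator, pointing right if it is pushing and left if it
is pulling. A segment receives letters only along arrows which point towards it.
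Suppose that this happens to a given segment only finitely often. After the last
occasion, the segment can only be rewritten, as in (1) or (2), or lose its first
letter. If we imagine the lost letters left in place, all the rewrites remain
valid. So there are only finitely many of them, and then only finitely many
losses. In particular, the segment sends letters to its neighbours only finitely
often. Since the arrows form no cycle, the result follows by induction.
\end{proof}

\section{Graphs of groups}

Let $G$ be the fundamental group of a finite connected graph of groups
\cite{Serre}, and regard the vertex groups $G_v$ as subgroups of $G$. For each
directed edge $f$ from $v$ to $v'$, we have an edge group $E_f\le G_v$ and an
element $t_f\in G$, with $t_{\bar f}=t_f^{-1}$ and
$t_f^{-1}E_ft_f=E_{\bar f}$. Here $t_f=1$ on a maximal tree.

We use the normal form theorem in the following form. Given vertices $v$ and
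$v'$, each element of $G$ can be written uniquely as
\begin{equation}\label{nf}
z_1t_{f_1}z_2t_{f_2}\cdots z_nt_{f_n}y .
\end{equation}
Here $f_1\cdots f_n$ is an edge path from $v$ to $v'$, we have $y\in G_{v'}$,
each $z_i$ is a chosen representative of a left coset of $E_{f_i}$ in the
adjacent vertex group, and $z_{i+1}\notin E_{f_{i+1}}$ whenever
$f_{i+1}=\bar f_i$. The choice of representatives is allowed to depend on $i$.

\begin{proposition}\label{gog}
Suppose that each $G_v$ has a system $\Sys_v$ which admits markers for $E_f$,
for all $f$ leaving $v$. Then $G$ has a system whose set of objects is the
disjoint union of the sets of objects of the $\Sys_v$. It admits markers for
every subgroup for which one of the $\Sys_v$ admits markers.
\end{proposition}

\begin{proof}
Keep the letters and rules of the $\Sys_v$, and choose a base object $o_v$ in
each. Let $f$ run from $v$ to $v'$. For each marker $\mu$ for $E_f$, add a
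pushing separator $\sS_\mu$, from the source of $\mu$ to $o_{v'}$, with value
$\overline\mu t_f$. For each marker rule $u\mu\to u'\mu'$, add the rule
$$u\sS_\mu\to u'\sS_{\mu'}y,$$
where $y$ is the normal loop at $o_{v'}$ which makes the values agree. This
exists because the required value lies in $E_{\bar f}$. Finally, let $z\nu$ be
the irreducible marked path from $o_{v'}$ which represents the trivial coset
$E_{\bar f}$. For each marker $\mu$ for $E_f$, add the rule
$$\sS_\mu z\sS_\nu\to y',$$
where $y'$ is the normal path of $\Sys_v$ with the same source, target and
value.

Rules of the last kind decrease the number of separators, and
Lemma~\ref{termination} applies to the others. So the rules are Noetherian. The
irreducible paths with a given source and target correspond exactly to the
expressions \eqref{nf}.

If $\Sys_{v'}$ admits markers for $K$, use the same markers and marker rules.
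Lemma~\ref{termination} applies again. Right multiplication of \eqref{nf} by an
element of $K$ changes only $y$, so each coset of $K$ has exactly one
irreducible representative with a given source.
\end{proof}

\begin{corollary}\label{closure}
\begin{enumerate}
\item If $H_1$ and $H_2$ are rewritable in $G$, then a single system for $G$
admits markers for both.
\item If $H$ is rewritable in $G$, and $K$ is rewritable in $H$, then $K$ is
rewritable in $G$.
\item If $K$ is rewritable in both $A$ and $A'$, then $A$ is rewritable in
$A*_KA'$.
\item The number of objects of a system can be increased by one, without losing
the markers for any subgroup.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Proposition~\ref{gog} and Example~\ref{easy} to the amalgams $G*_GG$,
$G*_HH$, $A*_KA'$ and $G*_11$ respectively.
\end{proof}

\section{Forgetting the objects}

Identifying all the objects of a connected groupoid has the effect of adding a
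free factor to its vertex group \cite{Higgins}. We need to know that markers
survive this operation, and that they can be made to consume the new free
generators.

\begin{proposition}\label{merge}
Let $\Sys$ be a system for $G$. For all sufficiently large $m$, the group
$G*F_m$ has a system with one object, which admits markers for $H*F_m$ whenever
$\Sys$ admits markers for $H$.
\end{proposition}

\begin{proof}
By Corollary~\ref{closure}(4), we may assume that the objects are
$o_0,\ldots,o_m$. Let $s_1,\ldots,s_m$ be a basis for $F_m$, and put $s_0=1$.
Keep the same letters and rules, but allow arbitrary strings of letters. A
letter $x$ from $o_i$ to $o_j$ is given the new value
$s_i\overline xs_j^{-1}$. A string breaks up into maximal paths, which we call
\textit{blocks}.

A rewrite acts within one block, and the number of blocks cannot increase. So
the rules are Noetherian. Two overlapping left-hand sides lie in a single path,
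so the rules are complete by Newman's lemma. The new values give a homomorphism
to $G*F_m$ from the monoid presented by the rules. It has an inverse, which
sends $g\in G$ to the normal loop at $o_0$ with old value $g$, and sends $s_i$
to the normal path from $o_i$ to $o_0$ with old value $1$. So we have a system
for $G*F_m$ with one object.

Now suppose that $\Sys$ admits markers for $H$. The subgroup $H*F_m$ is
generated by the paths whose old values lie in $H$. Given an irreducible string,
find the last block whose old value $g$ is not in $H$, if there is one. Record
the preceding blocks, the source of this block, and the coset $gH$. Right
multiplication by a path with old value in $H$ does not change the record, and
two strings with the same record lie in the same coset. So the records
correspond bijectively to the non-trivial left cosets of $H*F_m$.

Give each old marker $\mu$ with source $o_i$ the value $s_i\overline\mu$, and
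count it as part of the last block when dividing a marked string into blocks.
Let $w_o$ be the irreducible marked path of $\Sys$ from $o$ which represents
$H$. By the previous paragraph, each non-trivial coset has exactly one
representative in the set $\Omega$ of marked strings in which all blocks are
irreducible and the last block is not one of the $w_o$.

Introduce one new marker $\$$, with value $1$. Let $L$ be the greatest length of
the left-hand side of an old rule or marker rule. Keep the old marker rules and
add the following, in which $q$ is a non-empty path with target $o$:
\begin{enumerate}
\item $w_o\to\$$, for each object $o$;
\item $q\$\to\$$, if $qw_o$ is equal to $w_{o'}$ for some $o'$;
\item $q\$\to w$, if $q$ has length at most $L$ and $qw_o$ is reducible in
$\Sys$, where $w$ is the irreducible marked path to which it reduces.
\end{enumerate}
These are finitely many rules, and they preserve cosets of $H*F_m$.

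If a marked string ends in $x\$$, where $x$ is a letter with target $o$, define
its \textit{expansion} by replacing $\$$ with $w_o$. Any other marked string is
its own expansion. Each rewrite has one of three effects, unless it produces the
irreducible string $\$$. It may decrease the number of blocks of the expansion.
It may change one block of the expansion by a non-empty sequence of old
rewrites. Or it may leave the expansion unchanged, which happens only when (1)
or (2) is applied to a proper suffix of the last block. There cannot be
infinitely many consecutive steps of this last kind, since (1) removes the old
marker and (2) shortens the string. So the rules are Noetherian.

The expansion of an irreducible marked string other than $\$$ lies in $\Omega$,
by (1), (2) and (3). Conversely, each element of $\Omega$ is the expansion of
exactly one irreducible string. If its last block has no suffix of the form
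$w_o$, this is the element itself. Otherwise it is obtained by replacing the
longest such suffix with $\$$. The string $\$$ represents the trivial coset, and
the proof is complete.
\end{proof}

We say that $H$ is \textit{stably rewritable} in $G$ if $H*F_m$ is rewritable in
$G*F_m$ for some $m\ge0$. By Proposition~\ref{merge}, this then holds for all
sufficiently large $m$.

\section{A motivating example of probing}\label{motivation}

Let $G=\langle t,a\mid tat^{-1}=a^2\rangle$ and let $M=\langle t\rangle$. The
rules of Proposition~\ref{gog} push powers of $a$ to the right through
$t^{\pm1}$ whenever they can. To find a representative for a coset of $M$, one
might try to take the normal form and delete any letters $t^{\pm1}$ at its end.
This fails. The words $t^{-1}a^2$ and $a$ are both in normal form, yet they
represent the same coset, because $t^{-1}a^2=at^{-1}$. To reach $a$, we have to
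move $a^2$ to the \textit{left} through $t^{-1}$. A rule which does this would
undo one of the existing rules.

There is a further difficulty. Whether the last syllable can be moved to the
left depends on whether it lies in a certain edge group, here $\langle a\rangle$
or $\langle a^2\rangle$. The relevant edge group is determined by the last
stable letter, which may be arbitrarily far from the marker.

We will therefore label each syllable with the sign of the preceding stable
letter. The marker then sends a separator, called a \textit{probe}, leftwards
through the last syllable, to test for membership of the correct edge group. If
the probe reaches the stable letter, it destroys that letter. As we shall see,
the number of separators never increases during this process, whatever the order
in which the rules are applied.

\section{Probing}\label{probing}

A \textit{Magnus subgroup} of a one-relator group is generated by all but one of
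the generators, where the omitted generator occurs in the cyclically reduced
relator. By Magnus's Freiheitssatz, it is free on these generators
\cite[Chapter IV, \S5]{LS}.

\heading{The splitting.}\label{splitting}
Let $G=\langle t,B,a\mid r\rangle$, where $B$ is a finite non-empty set, and $r$
is a cyclically reduced word which involves $a$ and has exponent sum zero in
$t$. Let $M$ be the Magnus subgroup $\langle t,B\rangle$.

Following Magnus, put $a_i=t^iat^{-i}$ and $b_i=t^ibt^{-i}$ for $b\in B$. Write
$B[i,j]$ for the set of all $b_l$ with $b\in B$ and $i\le l\le j$. After
conjugation by a power of $t$, the relator becomes a cyclically reduced word
$r_0$ in the new letters, in which the least subscript on $a$ is $0$. Let
$k\ge0$ be the greatest subscript on $a$. Choose any $N\ge1$ such that all the
$b_i$ in $r_0$ lie in $B[-N,N-1]$. Define
\begin{align*}
V&=\langle a_0,\ldots,a_k,\ B[-N,N]\mid r_0\rangle,\\
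E_+&=\langle a_1,\ldots,a_k,\ B[-N,N]\rangle\le V,\\
E_-&=\langle a_0,\ldots,a_{k-1},\ B[-N,N]\rangle\le V.
\end{align*}
Thus $E_+$ and $E_-$ are Magnus subgroups of $V$. Let $U$ be the free group on
$a_1,\ldots,a_k$ and $B[-N,N+1]$.

Form a graph of groups with vertex groups $U$ and $V$, joined by two edges. The
first identifies $E_+$ with the subgroup of $U$ which has the same generators.
The second has stable letter $t$, and conjugates $E_-$ into $U$ by raising all
subscripts by one. Eliminating the subscripted generators shows that the
fundamental group is $G$.

In what follows, $X$ denotes $U$ or $V$, and $X'$ denotes the other one. The
symbols $\delta$ and $\eps$ denote signs. Put $c_{U,-}=t$, and put
$c_{X,\eps}=1$ in the other three cases. The edge groups in $X$ are
$$E_{X,\eps}=c_{X,\eps}E_\eps c_{X,\eps}^{-1}.$$
The Bass--Serre tree $T$ has vertices $gU$ and $gV$, for $g\in G$. Its edges of
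sign $\eps$ are the cosets $gE_\eps$, and the ends of $gE_\eps$ are the two
vertices $gc_{X,\eps}^{-1}X$. So the edges of sign $\eps$ at the vertex $X$
correspond to the left cosets of $E_{X,\eps}$ in $X$.

Let $M_V=\langle B[-N,N]\rangle$ and $M_U=\langle B[-N,N+1]\rangle$. In all four
cases, $M_X\cap E_{X,\eps}=c_{X,\eps}M_Vc_{X,\eps}^{-1}$. So $M_U$ and $M_V$ are
the vertex groups of a subgraph of groups, with fundamental group $M$, whose
reduced expressions remain reduced in $G$. Its Bass--Serre tree therefore embeds
in $T$. The image $T_M$ consists of the edges $mE_\eps$ and the vertices $mX$,
for $m\in M$. We have $M\cap X=M_X$, and the edges of sign $\eps$ of $T_M$ at
$X$ are the edges $mc_{X,\eps}E_\eps$ with $m\in M_X$.

\begin{proposition}\label{step}
If $E_+$ and $E_-$ are rewritable in $V$, then $M$ is rewritable in $G$.
\end{proposition}

We describe the system in this section and complete the proof in the next.

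\heading{Objects and letters.}
By Corollary~\ref{closure}(1), there is a system $\Sys_V$ for $V$ which admits
markers for $E_+$ and $E_-$. Let $\Sys_U$ be the free system for $U$, with one
marker for each $E_{U,\eps}$, as in Example~\ref{free}. We call the markers for
$E_{X,\eps}$ the \textit{$\eps$-markers} of $\Sys_X$. Choose a base object $o_X$
in each $\Sys_X$.

Take two copies of each $\Sys_X$, one for each sign. Their objects are written
$(o,\delta)$, and we call $\delta$ the \textit{sign} of the object. Take also
the free system for each $E_\eps$. Its object is written $\tau_\eps$, and its
letters are called \textit{tail letters}.

We add five kinds of separator. In the table, $\mu$ is any $\eps$-marker of
$\Sys_X$, and in the first two rows $o$ is its source. In the fourth row, $o$ is
any object of $\Sys_X$.
$$
\begin{array}{c|c|c|c|c}
\text{kind}&\text{source}&\text{target}&\text{value}&\\ \hline
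\sS&(o,\delta)&(o_{X'},\eps)&\overline\mu\,c_{X,\eps}c_{X',\eps}^{-1}
 &\text{pushing}\\
\sP&(o,\eps)&\tau_\eps&\overline\mu\,c_{X,\eps}&\text{pushing}\\
\sI&\tau_\eps&(o_X,\eps)&c_{X,\eps}^{-1}&\text{pushing}\\
\sR&(o,\delta)&(o,-\delta)&1&\text{pulling}\\
\sW&(o_X,-\eps)&\tau_\eps&c_{X,\eps}&\text{pulling}
\end{array}
$$
The letters of kind $\sP$ are the probes. We will often write the name of a kind
for a letter of that kind.

Associate the vertex $X$ of $T$ to each object coming from $\Sys_X$, and the
midpoint of the edge $E_\eps$ to $\tau_\eps$. A path then traces a
\textit{route} in $T$: after an initial part with value $g$, we are at the
$g$-translate of the point associated to the current object. A letter $\sS$
crosses an edge. A letter $\sP$ or $\sW$ moves from a vertex to the midpoint of
an adjacent edge, and a letter $\sI$ moves from a midpoint to an adjacent
vertex. All other letters stay in place. Immediately after $\sS$ or $\sI$, the
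sign of the object is the sign of the edge just used.

\heading{Standard paths.}
Let $z_0\mu_0$ be the irreducible marked path of $\Sys_X$ from $o_X$ which
represents the trivial coset $E_{X,\eps}$. A \textit{return} is a path
consisting of a letter $\sS$ or $\sI$ with target $(o_X,\eps)$, then the copy of
$z_0$, then a letter $\sS$ or $\sP$ made from $\mu_0$. Its route enters and
leaves a vertex by the same edge. There are finitely many returns.

A path is \textit{standard} if it is a reduced word in tail letters, or if it
contains no return and has the form $pq$, as follows. The \textit{stem} $p$ is
$$z_1\sS z_2\sS\cdots z_n\sS\qquad\text{or}\qquad
\sI z_1\sS z_2\sS\cdots z_n\sS,\qquad n\ge0.$$
The \textit{ending} $q$ is one of
$$w,\qquad w\sR,\qquad w\sW,\qquad z\sP e.$$
Here each $z_i\sS$ and $z\sP$ comes from an irreducible marked path of some
$\Sys_X$, while $w$ comes from a normal path, and $e$ is a reduced word in tail
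letters.

\begin{lemma}\label{standard}
There is exactly one standard path with any given source, target and value. Its
route is a geodesic.
\end{lemma}

\begin{proof}
The route of a standard path never leaves a vertex along the edge by which it
arrived. For $\sS$ and $\sP$, this would require a return. A letter $\sW$ uses
an edge whose sign is opposite to that of the current object. So the route is
the geodesic between its ends, and these are determined by the given data.

If the geodesic is a single midpoint, we take the unique reduced word in tail
letters with the right value. Otherwise there is exactly one stem which follows
the geodesic to its last vertex, because the irreducible marked paths from the
current object correspond bijectively to the edges of a given sign at the
current vertex. Let $\delta$ be the sign at the end of the stem. If the target
has the form $(o,\delta)$, the ending must be $w$. For $(o,-\delta)$ it must be
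$w\sR$, for $\tau_{-\delta}$ it must be $w\sW$, and for $\tau_\delta$ it must be
$z\sP e$. In each case, exactly one ending gives the required value.
\end{proof}

\heading{The rules.}\label{rules}
Below, $y$ always denotes the normal loop, at the appropriate object, which
makes the values of the two sides agree.
\begin{enumerate}
\item We keep the rules of the four copies of the $\Sys_X$, and free
cancellation of tail letters.
\item Each marker rule $u\mu\to u'\mu'$ of $\Sys_X$ gives rules
$u\sS\to u'\sS y$ and $u\sP\to u'\sP y$, wherever these separators are defined.
Those on the left are made from $\mu$ and those on the right from $\mu'$. For
each tail letter $x$, we also have $x\sI\to\sI y$.
\item For each letter $x$ in a copy of $\Sys_X$, we have $\sR x\to x'\sR$, where
$x'$ is the other copy of $x$. For each tail letter $x$, we have
$\sW x\to y\sW$.
\item Each return, and each path of one of the forms
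$$\sR\sS,\quad\sR\sP,\quad\sR\sR,\quad\sR\sW,\quad\sW\sI,\quad\sP\sI,$$
is rewritten to the standard path with the same source, target and value.
\end{enumerate}
The loops $y$ exist because in each case the required value lies in the relevant
edge group.

\heading{The marker rules.}\label{markerrules}
There is one marker $\sD$ at each $\tau_\eps$, with value $1$. By a
\textit{$B$-letter} we mean a letter $b_i^{\pm1}$ of one of the free systems.
The marker rules are as follows.
\begin{enumerate}
\item $x\sD\to\sD$, for each tail letter $x$ which is a $B$-letter.
\item $x\sP\sD\to\sP\sD$, for each $B$-letter $x$ in a copy of $\Sys_U$.
\item $\sW\sD\to z\sP e\sD$. Here $\sW$ has source $(o_X,\delta)$, and $z\sP e$
is the standard path from this source to $\tau_\delta$ with value
$c_{X,\delta}$.
\end{enumerate}
In each rule, both sides have values in $M$.

\section{Correctness of the probing rules}\label{correctness}

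Proposition~\ref{step} is a consequence of the next three lemmas, together with
Lemma~\ref{standard}.

\begin{lemma}
A path is irreducible if and only if it is standard.
\end{lemma}

\begin{proof}
A standard path contains no left-hand side of a rule. Conversely, by
\ref{rules}, in an irreducible path nothing can follow $\sR$ or $\sW$, and
nothing can precede $\sI$. It follows that only tail letters can follow $\sP$.
So the path has the shape of a standard path. Rules (1) and (2) show that its
pieces are irreducible, and rule (4) shows that it contains no return.
\end{proof}

\begin{lemma}
The rules and marker rules are Noetherian.
\end{lemma}

\begin{proof}
Each left-hand side in \ref{rules}(4) has two separators. The geodesic between
the ends of its route is a point, a half-edge or an edge. If this geodesic is
not a point and ends at a vertex, then the sign of the target is the sign of the
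edge used, so the standard path has no $\sR$. In every case, therefore, the
right-hand side has at most one separator. No other rule changes the number of
separators. So a sequence of rewrites uses \ref{rules}(4) only finitely often.

After that, no rule increases the number of pulling separators, and
\ref{markerrules}(3) decreases it. So this rule too is used only finitely often.

The remaining steps are of the forms allowed in Lemma~\ref{termination}. We
regard \ref{markerrules}(2) as an extra marker rule for the separator $\sP$,
which adds no letters on the right. It acts only on a segment from $\Sys_U$, and
all the rules and marker rules for such a segment shorten it. So the Noetherian
hypothesis of that lemma is satisfied.
\end{proof}

\begin{lemma}
For each source object and each coset $gM$, there is exactly one irreducible
marked path which represents $gM$.
\end{lemma}

\begin{proof}
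Since $\sW\sD$ is reducible, an irreducible marked path has the form $e\sD$ or
$pz\sP e\sD$, where the part before $\sD$ is standard.

First consider the irreducible marked endings $z\sP e\sD$ from a fixed object
$(o,\eps)$ coming from $\Sys_X$. Write the value of such an ending as
$uc_{X,\eps}$, with $u\in X$. We make two claims.
\begin{enumerate}
\item[(a)] The elements $u$ form a set of representatives for the left cosets of
$M_X$ in $X$.
\item[(b)] The part $z\sP$ comes from the marked path representing the trivial
coset $E_{X,\eps}$ if and only if $uM_X$ meets $E_{X,\eps}$.
\end{enumerate}
For $X=V$, the part $z\sP$ runs through representatives for the cosets of
$E_\eps$ in $V$. The word $e$ runs through the reduced words not ending in a
$B$-letter, which represent the cosets of $M_V$ in $E_\eps$. Both claims follow,
since $M_V\le E_\eps$.

For $X=U$, the reduced word for $u$ is $ze'$, where $e'$ is $e$ with its
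subscripts raised by one if $\eps=-$, and $e'=e$ otherwise. Moreover $e'$ is the
longest suffix of this word in the generators of $E_{U,\eps}$. Marker rules (1)
and (2) say exactly that $ze'$ does not end in a $B$-letter. This proves (a).
Every element of $uM_U$ has a reduced word beginning with $ze'$. So $uM_U$ meets
$E_{U,\eps}$ if and only if $z$ is empty, which is (b).

Now let $Y=gT_M$, a subtree of $T$ which depends only on $gM$. Suppose that
$p$ is a stem and $z\sP e\sD$ an irreducible marked ending, and that their
product represents $gM$. Then $gM=\overline puM$, so the last vertex
$\overline pX$ of the route lies in $Y$. If $p$ is not empty, the route arrives
at this vertex by the edge $\overline pc_{X,\eps}E_\eps$. By the description of
$T_M$ in \ref{splitting}, this edge lies in $Y$ if and only if $uM_X$ meets
$E_{X,\eps}$. By (b), this happens if and only if the product has a return
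ending at $\sP$. So the product is irreducible precisely when $p$ is empty or
its last edge is outside $Y$.

Suppose that the source is $\tau_\eps$ and that the edge $E_\eps$ lies in $Y$.
Then the route of any stem ending in $Y$ stays in $Y$, so there is no
irreducible representative $pz\sP e\sD$. The set $gM\cap E_\eps$ is a single
coset of $M_V$, and this gives exactly one irreducible representative $e\sD$.

In all other cases there is no representative $e\sD$. The vertex $\overline pX$
must be the point of $Y$ nearest to the start of the route, and this determines
$p$. The set $\overline p^{\,-1}gM\cap X$ is then a single coset of $M_X$. By
(a), it determines exactly one ending.
\end{proof}

\section{Magnus subgroups and the main theorem}

\begin{theorem}\label{magnus}
Every Magnus subgroup of a finitely generated one-relator group is stably
rewritable.
\end{theorem}

\begin{proof}
Let $M$ be the Magnus subgroup and $a$ the omitted generator. Up to a cyclic
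permutation, the relator is
$$r=a^{\eps_1}m_1a^{\eps_2}m_2\cdots a^{\eps_n}m_n,\qquad m_i\in M,$$
where $n\ge1$, and $m_i\ne1$ whenever $\eps_{i+1}=-\eps_i$. Subscripts here are
read modulo $n$. We call the $m_i$ the \textit{coefficients}, and use induction
on $n$.

If all the $\eps_i$ are equal and all the $m_i$ are equal, then $G$ is the free
product of $M$ and a cyclic group of order $n$. The latter has the one-object
system $x^n\to1$. So $M$ is rewritable by Corollary~\ref{closure}(3). This
includes the case $n=1$. From now on we exclude this possibility.

We first reduce to the case where $M$ is generated by the coefficients and has
rank at least two. Adjoin a free generator $s$ to both $G$ and $M$, and
substitute $a=a's$. This changes neither $n$ nor the question at issue. Let $K$
be the subgroup generated by the new coefficients. If both signs occur, then $K$
contains elements $sm_is^{-1}$ and $m_j$, with $m_i$ and $m_j$ non-trivial. If
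only one sign occurs, then the new coefficients are the $sm_i$, or the
$m_is^{-1}$, and they are not all equal. In either case $K$ is not abelian, so
it is free of rank at least two.

Rename the enlarged groups $G$ and $M$, and rename $a'$ as $a$. Let $G_K$ be the
quotient of $K*\langle a\rangle$ by the relator $r$. Then $K$ is a Magnus
subgroup of $G_K$, and for every $m$ we have
$$G*F_m=(M*F_m)*_{K*F_m}(G_K*F_m).$$
By Example~\ref{free} and Corollary~\ref{closure}(3), it is enough to show that
$K$ is stably rewritable in $G_K$. This is the desired reduction.

So assume that $M$ is generated by the coefficients and has rank at least two.
There is an epimorphism $\phi:M\to\Z$ with $\sum\phi(m_i)=0$. Choose a basis
$\{t\}\cup B$ of $M$ with $\phi(t)=1$ and $\phi(B)=0$. We are now in the
situation of \ref{splitting}. Consecutive subscripts on $a$ in $r_0$ differ by
the numbers $\phi(m_i)$. These are not all zero, so $k\ge1$. Hence each of $a_0$
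and $a_k$ occurs in $r_0$ fewer than $n$ times. By induction, $E_+$ and $E_-$
are stably rewritable in $V$.

Increasing $N$ by $j$ replaces $V$ and $E_\pm$ by $V*F_m$ and $E_\pm*F_m$, where
$m=2j|B|$. So, for large $N$, both $E_+$ and $E_-$ are rewritable in $V$. By
Proposition~\ref{step}, $M$ is rewritable in $G$.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{main}
Let $G=\langle x_1,\ldots,x_d\mid r\rangle$, with $d\ge3$. Then $G$ has a finite
complete rewriting system.
\end{theorem}

\begin{proof}
We may assume that $r$ is cyclically reduced and not empty. Let $a$ be a
generator which occurs in $r$. The other generators span a free group of rank at
least two. After a change of basis in this free group, we are in the situation
of \ref{splitting}, with $|B|=d-2\ge1$. By Theorem~\ref{magnus}, we can choose
$N$ so large that $E_+$ and $E_-$ are rewritable in $V$.

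For $j\ge0$, put
\begin{align*}
V_j&=\langle a_0,\ldots,a_k,\ B[-N,N+j]\mid r_0\rangle,\\
A_j&=\langle a_0,\ldots,a_{k-1},\ B[-N,N+j-1]\rangle\le V_j,\\
A'_j&=\langle a_1,\ldots,a_k,\ B[-N+1,N+j]\rangle\le V_j.
\end{align*}
For each $j$, the group $G$ is the HNN extension of $V_j$ in which $t$
conjugates $A_j$ to $A'_j$ by raising subscripts.

We have $V_0=V$, $A_0\le E_-$ and $A'_0\le E_+$. By Example~\ref{free} and
Corollary~\ref{closure}(2), both $A_0$ and $A'_0$ are rewritable in $V$. By
Corollary~\ref{closure}(1), a single system admits markers for both. So, by
Proposition~\ref{merge}, for all large $m$ the group $V*F_m$ has a system with
one object which admits markers for $A_0*F_m$ and $A'_0*F_m$.

Take $m=j|B|$, with $j$ large. No generator with subscript $N$ or more in the
families $b_i$ occurs in $r_0$. We therefore obtain an isomorphism
$V_j\to V*F_m$ by sending each $b_{N+j}$ to $b_N$, sending $B[N,N+j-1]$ to a
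basis of $F_m$, and fixing the other generators. It takes $A_j$ to $A_0*F_m$ and
$A'_j$ to $A'_0*F_m$.

Now apply Proposition~\ref{gog} to the HNN extension of $V_j$. There is one
vertex, and its system has one object. The resulting system for $G$ has one
object, and so is a finite complete rewriting system.
\end{proof}

\begin{corollary}
If $G$ is any finitely generated one-relator group, then $G*\Z$ has a finite
complete rewriting system.
\end{corollary}

\begin{proof}
If $G$ has at least two generators, apply Theorem~\ref{main}. If $G$ is cyclic,
take the union of complete systems for the two factors.
\end{proof}

\section{The past and the future}\label{future}

\heading{Comparison with infinite sets of rules.}
The method of \cite{ES} keeps the given generators and the \textit{shortlex}
ordering, and uses an automaton to describe the rules. We have put the
finite-state information into the alphabet instead. Many of our letters
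represent the same group element, and many of our rules increase length. We have
made no attempt to limit the size of the systems, and we do not suggest that a
Knuth--Bendix program would find them unaided. On the other hand, they exist for
groups to which automatic methods cannot apply, such as the free product of the
Baumslag--Gersten group with $\Z$.

\heading{Two generators.}
The hypothesis $d\ge3$ is used in Theorem~\ref{main} only to make $B$ non-empty.
Widening the range of subscripts then supplies as many free generators as we
wish, all lying in both edge groups, and these are what Proposition~\ref{merge}
needs. With two generators there is no such supply. The remaining case would
follow from a positive answer, for these groups, to the question of Pride and
Wang \cite{PW} whether a finite complete system for a free product yields one
for its factors. We leave it open.

\end{document}
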